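\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\EO}{\mathsf{EO}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Deterministic Submodular Function Minimization\\ with $O(n\log n)$ Subgradients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a submodular function on $n$ elements can be minimized deterministically in strongly polynomial time $O(n^2\log n\,\EO+n^3\log n)$, where $\EO$ is the cost of one evaluation. The algorithm accesses the function only through $O(n\log n)$ subgradients of its Lov\'asz extension, so it needs $O(n\log n)$ rounds of queries. Both counts are optimal up to logarithmic factors, and both were previously known only with exponential running time. Function values are only added, subtracted and compared, and all other numbers have $O(\log n)$ bits. The previous fastest algorithm, due to Ene and Nguyen (2026), has the same bound on evaluations, but it is randomized, assumes exact real arithmetic, and uses $O(n^3\log^{O(1)}n)$ additional time and $O(n^2\log n)$ rounds. Our bounds extend to the minimum-norm base and to line search in a submodular polyhedron.
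\end{abstract}

\section{Introduction}

Submodular function minimization contains minimum cut and matroid intersection as special cases, and it has long been a meeting point of combinatorial and convex optimization. The input is a submodular function on $n$ elements, accessed through a value oracle, and the goal is a set of least value. Gr\"otschel, Lov\'asz and Schrijver \cite{GLS88} solved the problem in strongly polynomial time. Combinatorial algorithms followed \cite{Sch00,IFF01,Orl09,IO09}, and then faster algorithms based on cutting planes \cite{LSW15,DVZ21,Jia22,JLSZ24}. The fastest is that of Ene and Nguyen \cite{EN26}, which makes $O(n^2\log n)$ evaluations and works in exact real arithmetic. Its additional time is $O(n^3\log^{O(1)}n)$ with randomization and $O(n^{\omega+1}\log^{O(1)}n)$ without, where $\omega$ is the matrix multiplication exponent.

Two other measures of oracle access have been studied: the number of subgradients of the Lov\'asz extension, and the number of adaptive rounds of evaluations. A subgradient amounts to the values of the function on one chain of sets, and it takes one round. Every algorithm needs $\Omega(n)$ subgradients \cite{CLSW17}, and every algorithm with polynomially many evaluations needs $\Omega(n/\log n)$ rounds \cite{CGJS22}. Jiang \cite{Jia22} showed that $O(n\log n)$ subgradients suffice if exponential time is allowed, while his polynomial time algorithm uses $O(n^2\log\log n/\log n)$. The algorithm of \cite{EN26} computes $O(n\log n)$ subgradients, but it also runs up to $O(n^2)$ binary searches one after another, so its analysis gives $O(n^2\log n)$ rounds. We obtain Jiang's exponential time bound with a deterministic algorithm that also improves the running time of \cite{EN26}.

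\begin{thm}\label{thm:main}
Let $h$ be a real-valued submodular function on $n$ elements, given by a value oracle with running time $\EO$. There is a deterministic algorithm that finds a minimizer of $h$ using
\begin{enumerate}
\item the values of $h$ on $O(n\log n)$ chains, and thus $O(n^2\log n)$ evaluations in $O(n\log n)$ rounds;
\item $O(n^2\log^2n)$ additions, subtractions and comparisons of function values;
\item $O(n^3\log n)$ arithmetic operations on integers of $O(\log n)$ bits.
\end{enumerate}
Its total running time is $O(n^2\log n\,\EO+n^3\log n)$.
\end{thm}

The number of subgradients is optimal up to a factor $O(\log n)$, and the number of rounds up to a factor $O(\log^2n)$. The theorem does not lower the number of evaluations, and we do not know whether $o(n^2\log n)$ evaluations or $O(n)$ subgradients suffice.

One run of the same algorithm also solves two parametric problems. These are usually solved by calling a minimization algorithm many times \cite{Fuj80,GGJ17}, or by parametric search \cite{Nag07}.

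\begin{thm}\label{thm:param}
Let $h$ be submodular with $h(\varnothing)=0$ and let $a\in\R^n$. If input values may also be multiplied and divided, the following can be computed within the bounds of Theorem~\ref{thm:main}.
\begin{enumerate}
\item For $a>0$: a chain that contains a minimizer of $h(X)-\lambda a(X)$ for every $\lambda\in\R$, and the point of the base polytope that minimizes $\sum_ux_u^2/a_u$.
\item For $h\ge0$ and any $a$ with a positive entry: the largest $\lambda$ such that $\lambda a(X)\le h(X)$ for all $X$.
\end{enumerate}
\end{thm}

The closest earlier work is \cite{EN26}. We take from it the plan of running one cutting plane method through all contractions, with every cut relaxed by an inverse polynomial amount. Shifting the function so that it is nonnegative on the queried chain is the sliding technique of \cite{DVZ21,EN26}. Reducing the dimension along a thin integer direction goes back to \cite{GLS88,Jia22}. Our cutting plane method belongs to the volumetric family \cite{Vai96,LSW15,JLSW20}, and its center resembles the second-order perceptron \cite{CCG05}. Obozov and Gasnikov \cite{OG26} recently gave a deterministic volumetric method with $O(n^2)$ work per iteration. As in their method, our rows have reference weights whose corrections are paid for by the potential. Their method uses fast matrix multiplication and exact real arithmetic, and substituting it into \cite{EN26} would not reduce the number of rounds. Section~\ref{sec:overview} describes the new ingredients.

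\section{Preliminaries}

The ground set is $U=\{1,\dots,n\}$ with $n\ge2$. A function $f\colon2^U\to\R$ is submodular if $f(X)+f(Y)\ge f(X\cap Y)+f(X\cup Y)$ for all $X,Y$. For $b\in\R^n$ we write $b(X)=\sum_{u\in X}b_u$. If $f(\varnothing)=0$, the base polytope of $f$ consists of the vectors $x$ with $x(U)=f(U)$ and $x(X)\le f(X)$ for all $X$. Logarithms are natural unless a base is shown. Throughout we use the constants
\[
k=2^8,\qquad \kappa=2^{-10},\qquad N=2^{20}n,\qquad \delta=N^{-30},
\]
and $\eta$ is the largest power of two that is at most $N^{-33}$. We have not tried to optimize them.

\subsection{Chains and greedy vectors}

A \emph{chain} is an ordered partition $(C_1,\dots,C_p)$ of $U$ into nonempty \emph{blocks}. Its prefixes are $P_j=C_1\cup\dots\cup C_j$ for $0\le j\le p$. The differences $h(P_j)-h(\varnothing)$ are partial sums of the greedy vector of any ordering that refines the chain, so one subgradient of the Lov\'asz extension determines them \cite{Edm70,Lov83}.

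When $X$ is a union of blocks, we set $\chi_j=1$ if $C_j\subseteq X$ and $\chi_j=0$ otherwise. If $\chi_j=1$, submodularity gives $f(P_j)-f(P_{j-1})\le f(X\cap P_j)-f(X\cap P_{j-1})$. Summing over $j$,
\begin{equation}\label{eq:greedy}
\sum_{j=1}^p\chi_j\bigl(f(P_j)-f(P_{j-1})\bigr)\le f(X)-f(\varnothing).
\end{equation}

\subsection{Rank-one updates}

For $M\succ0$ let $\|x\|_M=\sqrt{x^\top Mx}$. Let $q=b^\top M^{-1}b$ and $1+\alpha q>0$. We use the standard facts $bb^\top\preceq qM$ and
\begin{equation}\label{eq:rankone}
\det(M+\alpha bb^\top)=(1+\alpha q)\det M,\qquad
(M+\alpha bb^\top)^{-1}=M^{-1}-\frac{\alpha M^{-1}bb^\top M^{-1}}{1+\alpha q}.
\end{equation}

\section{Overview of the algorithm}\label{sec:overview}

The algorithm keeps a partition of $U$ such that every minimizer is a union of blocks. Each block has a representative element. A cutting plane method in $\R^n$ supplies a center $x$ and a matrix $M$ that defines an ellipsoid around it. An iteration picks a point in this ellipsoid, sorts the blocks by the coordinates of their representatives, evaluates $h$ on the prefixes, and turns the values into a cut. Four ingredients give the improved bounds.

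\begin{itemize}
\item \emph{Deep cuts replace the search for arcs.} Our cut is a nonnegative combination of differences of consecutive representatives. If their coordinates at the query point are $\delta$ apart, then that point violates the cut by $\delta$. Such a point exists unless the ellipsoid is thin in a direction $e_u-e_v$. In that case no minimizer separates $u$ from $v$, and we merge their blocks. Hence we do not need the implication graph of \cite{IFF01,LSW15,DVZ21,EN26} or the evaluations that build it.
\item \emph{Merging does not affect the geometry.} A merge only changes which coordinates of the query point are read. There is no restriction to a subspace and no recentering.
\item \emph{The rows are colored.} The potential is a sum of $k$ log-determinants, one for each color, minus a quadratic penalty. A new row pays a penalty measured in the sum of the $k$ matrices, but it gains in one color, where its leverage is $k$ times larger. A plain quadratic penalty then suffices, and the center is given by a formula that does not involve leverage scores.
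\item \emph{Ties are broken deterministically.} A random direction would spread the coordinates apart. We construct such a direction in time $O(n^2\log n)$ and reuse it for $\Omega(\log n)$ operations.
\end{itemize}

Each cut raises the potential by a constant, and the potential never exceeds $O(n\log n)$. This bounds both the number of chains and the number of rank-one updates. Sections~\ref{sec:cuts}--\ref{sec:alg} use exact arithmetic, and Section~\ref{sec:time} shows that $O(\log n)$ bits suffice.

\section{Deriving deep cuts from chains}\label{sec:cuts}

The following inequality is the only use of submodularity in the proof of Theorem~\ref{thm:main}.

\begin{lem}[Chain inequality]\label{lem:chain}
Let $f$ be submodular and nonnegative on the prefixes $P_0,\dots,P_p$ of a chain. Every union of blocks $X$ satisfies
\[
\sum_{j=1}^{p-1}f(P_j)(\chi_j-\chi_{j+1})\le f(X).
\]
\end{lem}

\begin{proof}
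The left side of \eqref{eq:greedy} equals this sum plus $\chi_pf(U)-\chi_1f(\varnothing)$. So the sum is at most $f(X)-(1-\chi_1)f(\varnothing)-\chi_pf(U)\le f(X)$.
\end{proof}

\textbf{Profiles.} Let $\F$ be an unknown family of subsets of $U$. A \emph{profile oracle} for $\F$ receives a chain and returns numbers $H_1,\dots,H_{p-1}\ge0$ such that
\begin{equation}\label{eq:profile}
\sum_{j=1}^{p-1}H_j(\chi_j-\chi_{j+1})\le0\qquad\text{for every $X\in\F$ that is a union of blocks.}
\end{equation}
For $p=1$ the profile is empty and counts as zero. To minimize $h$, we let $\F$ be the family of all minimizers and return
\begin{equation}\label{eq:sfm}
H_j=h(P_j)-\mu,\qquad\text{where }\mu=\min_{0\le j\le p}h(P_j).
\end{equation}
Lemma~\ref{lem:chain} applied to $f=h-\mu$ gives \eqref{eq:profile}.

\textbf{The cut.} A point $z\in\R^n$ is \emph{spread} if $|z_u-z_v|\ge\delta$ for all distinct representatives $u,v$. Given a spread point, order the blocks so that their representatives $r_1,\dots,r_p$ satisfy $z_{r_1}>\dots>z_{r_p}$, and query this chain. If $\sigma=\max_jH_j$ is positive, round $H_j/\sigma$ down to a multiple $\beta_j$ of $\eta$ and set
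\begin{equation}\label{eq:cut}
b=\sum_{j=1}^{p-1}\beta_j(e_{r_j}-e_{r_{j+1}}).
\end{equation}

\begin{lem}[A nonzero profile gives a deep cut]\label{lem:cut}
The vector \eqref{eq:cut} satisfies $1/n\le\|b\|_\infty\le1$ and $\ip bz\ge\delta$. Moreover, $b(X)\le n\eta$ for every $X\in\F$ that is a union of blocks.
\end{lem}

\begin{proof}
All $\beta_j$ lie in $[0,1]$, and one of them equals $1$. The entry of $b$ at $r_j$ is $\beta_j-\beta_{j-1}$, with $\beta_0=\beta_p=0$, and the other entries are zero. This gives the bounds on $\|b\|_\infty$. Next, $\ip bz=\sum_j\beta_j(z_{r_j}-z_{r_{j+1}})\ge\delta\sum_j\beta_j\ge\delta$. Finally, $b(X)=\sum_j\beta_j(\chi_j-\chi_{j+1})$ differs from the sum in \eqref{eq:profile}, divided by $\sigma$, by at most $n\eta$.
\end{proof}

\section{Cutting plane method with colored rows}\label{sec:cpm}

\subsection{The state and the potential}

The state is a list of \emph{rows}, initially empty. Row $i$ has a vector $b_i$, a multiplier $\varphi_i>0$, a reference weight $w_i>0$ and a color $c_i\in\{1,\dots,k\}$. Define
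\[
M_c=I+\sum_{i:\,c_i=c}w_i^2b_ib_i^\top,\qquad M=\sum_{c=1}^kM_c=kI+\sum_iw_i^2b_ib_i^\top,
\]
\[
\rho_i=\frac{\varphi_i}{w_i},\qquad \ell_i=w_i^2\,b_i^\top M_{c_i}^{-1}b_i,\qquad y=\sum_i\varphi_ib_i,\qquad S=\sum_i\varphi_i.
\]
The scores $\ell_i$ lie in $[0,1]$, and those of one color add up to at most $n$. The \emph{center} is
\[
x=-M^{-1}\sum_i(w_i-\delta w_i^2)\,b_i.
\]
Neither $M$ nor $x$ depends on the multipliers. The potential is
\[
\Psi=\sum_{c=1}^k\log\det M_c-8Q,\qquad Q=\sum_i(\rho_i-1)^2+\frac{\|y\|_2^2}{k}+2\delta S.
\]
It is zero for the empty list. A vector $b$ is \emph{admissible} if $1/n\le\|b\|_\infty\le1$ and $\ip bz\ge\delta$ for some $z$ with $\|z-x\|_M\le1/100$.

\subsection{The operations}

The subroutine $\textsc{Transfer}(b,t)$ computes $\zeta=tM^{-1}b$ and replaces every $\varphi_i$ by $\varphi_i-w_i^2\ip{b_i}{\zeta}$. There are three operations.

\begin{itemize}
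\item $\textsc{Insert}(b)$. Let $q=b^\top M^{-1}b$. Choose a power of two $s$ with $1/256\le s^2q\le1/32$, and a color $c$ that maximizes $b^\top M_c^{-1}b$. Run $\textsc{Transfer}(b,s)$. Then append a row with vector $b$, color $c$, and multiplier and weight both equal to $s$.
\item $\textsc{Reset}(i)$. Set $w_i$ to $\varphi_i$.
\item $\textsc{Retire}(i)$. Remove row $i$. With the matrix $M$ and center $x$ of the remaining list, run $\textsc{Transfer}(b_i,-\varphi_i)$. If $\ip{b_i}{x}>\delta$, run $\textsc{Insert}(b_i)$ as part of this operation. Otherwise we call the operation a \emph{deletion}.
\end{itemize}

To \emph{clean up}, repeat the following while it applies: if some row has $|\rho_i-1|\ge1/2$, reset it; otherwise, if some row has $\ell_i\le\kappa$, retire it. The state is \emph{clean} when neither rule applies. A \emph{run} repeatedly inserts an admissible vector into a clean state and then cleans up.

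For a vector $b$ and a number $s\ge0$, let
\[
Q_b(s)=\sum_i(\rho_i-1)^2+\frac{\|y+sb\|_2^2}{k}+2\delta(S+s).
\]
This is the value that $Q$ would have after appending a row with vector $b$, multiplier $s$ and ratio $\rho=1$.

\begin{lem}[Transfer identity]\label{lem:transfer}
Let $q=b^\top M^{-1}b$, and let primes denote values after $\textsc{Transfer}(b,s_1-s_0)$. Then $|\rho_i'-\rho_i|\le|s_1-s_0|\sqrt q$ for every row, and
\[
Q_b'(s_1)-Q_b(s_0)=q(s_1^2-s_0^2)-2(s_1-s_0)\bigl(\ip bx-\delta\bigr).
\]
\end{lem}

\begin{proof}
Let $t=s_1-s_0$. We have $\rho_i'-\rho_i=-w_i\ip{b_i}{\zeta}$ and
\[
\sum_iw_i^2\ip{b_i}{\zeta}^2+k\|\zeta\|_2^2=\|\zeta\|_M^2=t^2q,
\]
which gives the first claim. Also $y'=y-(M-kI)\zeta$, so $y'+s_1b=y+s_0b+k\zeta$. Since $\sum_i\rho_iw_ib_i=y$, the three terms of $Q_b$ change by
\[
-2\Bigl\langle y-\sum_iw_ib_i,\zeta\Bigr\rangle+\sum_iw_i^2\ip{b_i}{\zeta}^2,\qquad
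2\ip{y+s_0b}{\zeta}+k\|\zeta\|_2^2,\qquad
2\delta t-2\delta\Bigl\langle\sum_iw_i^2b_i,\zeta\Bigr\rangle.
\]
The terms containing $y$ cancel. By the definition of $x$, the total is
\[
t^2q+2s_0\ip b\zeta-2\ip{Mx}{\zeta}+2\delta t=q(t^2+2s_0t)-2t\bigl(\ip bx-\delta\bigr).\qedhere
\]
\end{proof}

\begin{lem}[Progress of each operation]\label{lem:progress}
In a run, $1/4\le\rho_i\le2$ holds for all rows between operations. A deletion lowers $\Psi$ by at most $0.01$, and every other operation raises $\Psi$ by at least $0.6$. Each operation replaces $M$ by a matrix $M'\preceq4M$.
\end{lem}

\begin{proof}
\emph{Insertion.} Let $\gamma=s^2q\in[1/256,1/32]$. All ratios lie in $(1/2,3/2)$ beforehand. By Lemma~\ref{lem:transfer} they move by at most $\sqrt\gamma<1/4$. Also $M'\preceq(1+\gamma)M$.

For any vector $g$ and any color $c$ we have $b^\top M_c^{-1}b\ge2\ip bg-g^\top M_cg$. Take $g=kM^{-1}b$ and average over the $k$ colors. The right side averages to $kq$, so the chosen color has $b^\top M_c^{-1}b\ge kq$. Its log-determinant therefore grows by at least $\log(1+k\gamma)$. The function $\log(1+k\gamma)-8\gamma$ is increasing on our range, so
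\begin{equation}\label{eq:gain}
\log(1+k\gamma)-8\gamma\ge\log2-1/32>0.66.
\end{equation}
By Lemma~\ref{lem:transfer} with $s_0=0$, the penalty $Q$ grows by $\gamma-2s(\ip bx-\delta)$. Admissibility and Cauchy--Schwarz give $\ip bx-\delta\ge-\sqrt q/100$. Hence $\Psi$ grows by at least $0.66-16\sqrt\gamma/100>0.63$.

\emph{Reset.} The multipliers and the other ratios do not change, so $Q$ drops by $(\rho_i-1)^2$. The determinant of $M_{c_i}$ is multiplied by $1+(\rho_i^2-1)\ell_i\ge\min\{1,\rho_i^2\}$. If $\rho_i\ge3/2$, the gain is at least $2$. If $1/4\le\rho_i\le1/2$, it is at least $8(1-\rho_i)^2+2\log\rho_i$. This expression is decreasing on $[1/4,1/2]$, and its value at $1/2$ is $2-2\log2>0.61$. Finally, $\rho_i\le2$ gives $M'\preceq4M$.

\emph{Retirement.} All ratios lie in $(1/2,3/2)$ beforehand, and $\ell_i\le0.001$. Removing the row lowers the log-determinant of its color by $-\log(1-\ell_i)<0.002$. Put $b=b_i$ and $s_0=\varphi_i$, and let $M_{c_i}$, $M$, $x$, $q$ and $Q_b$ refer to the remaining list. The old value of $Q$ is at least $Q_b(s_0)$. Since $M\succeq M_{c_i}$, \eqref{eq:rankone} gives
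\[
s_0^2q\le\rho_i^2\,w_i^2\,b^\top M_{c_i}^{-1}b=\rho_i^2\,\frac{\ell_i}{1-\ell_i}<\frac1{256}.
\]
If $\ip bx\le\delta$, Lemma~\ref{lem:transfer} with $s_1=0$ shows that $Q$ does not increase and that the ratios move by less than $1/16$. So a deletion loses less than $0.002$.

Suppose $\ip bx>\delta$. The multiplier $s_1$ chosen by \textsc{Insert} has $\gamma=s_1^2q\ge1/256$, so $s_1>s_0$. The two transfers use the same matrix, and together they form $\textsc{Transfer}(b,s_1-s_0)$. By Lemma~\ref{lem:transfer}, the ratios move by at most $\sqrt\gamma<1/4$ and $Q$ grows by at most $\gamma$. By \eqref{eq:gain}, $\Psi$ grows by more than $0.65$. In both cases the new matrix is at most $33/32$ times the original one.
\end{proof}

\subsection{The global count of operations}

\begin{lem}[Operation and row bounds]\label{lem:global}
Let $B=2^{14}n\log N$. A run performs at most $4B$ operations. Between operations there are at most $N$ rows, $S\le N^{32}$, and $\|y\|_1\le N^{3/2}$.
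\end{lem}

\begin{proof}
\emph{A lower bound on the potential.} Consider a finite initial part of the run, and let $T$ be the number of its operations that are not deletions. Each deletion shortens the list, so there are at most $T$ deletions. Lemma~\ref{lem:progress} gives $\Psi\ge T/2$.

\emph{An upper bound on the potential.} Since $w_i\le4\varphi_i$ and $\|b_i\|_2^2\le n$, the trace of $M_c$ is at most $n(1+16S^2)$. Hence $\log\det M_c\le2n\log(1+4S)$. Apply $\log t\le\log A+t/A$ with $A=kn/\delta$ to get
\[
\sum_c\log\det M_c\le2kn\log(kn/\delta)+2\delta+8\delta S\le B+8\delta S.
\]
Substituting into the definition of $\Psi$,
\[
T/2+8\delta S+\|y\|_2^2/32\le B.
\]
So there are at most $2T\le4B$ operations. Since $\log N\le N/2^{16}$, we have $B\le N^2/2^{22}$. This gives $S\le N^{32}$ and $\|y\|_2\le N$, and thus $\|y\|_1\le N^{3/2}$.

\emph{The number of rows.} In a clean state every score is at least $\kappa/2$, and the scores add up to at most $kn$. So there are at most $2^{19}n$ rows. An insertion adds one row, and cleaning up adds none.
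\end{proof}

\subsection{Thin pairs}

The multipliers bound the norm of every set that satisfies the cuts.

\begin{lem}[A thin pair is not separated]\label{lem:thin}
In a clean state, let $X\subseteq U$ satisfy $b_i(X)\le n\eta$ for every row. If $\|e_u-e_v\|_{M^{-1}}<2N^{-2}$, then $X$ contains both of $u,v$ or neither.
\end{lem}

\begin{proof}
We have $|b_i(X)|\le2n\eta-b_i(X)$. By Lemma~\ref{lem:global},
\[
\sum_i\varphi_i|b_i(X)|\le2n\eta S-y(X)\le1+N^{3/2}.
\]
In a clean state $w_i\le2\varphi_i$, so
\[
\|\one_X\|_M\le\sqrt{kn}+\sum_iw_i|b_i(X)|\le N^2/2.
\]
By Cauchy--Schwarz, the integer $\ip{e_u-e_v}{\one_X}$ has absolute value less than $1$. Hence it is zero.
\end{proof}

\section{Computing a spread query point}\label{sec:spread}

When no pair of representatives is thin, we need a spread point near the center. We first find a short direction $d$ on which all representatives differ, and then choose a step along $d$ that avoids all ties. Both steps use the following lemma.

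\begin{lem}[Avoiding weighted points]\label{lem:avoid}
Given reals $t_i$ with integer levels $L_i\ge0$, one can compute $t\in[0,1]$ and integers $j_i\ge0$ such that
\[
|t-t_i|\ge9^{-j_i-1}\quad\text{for all }i,\qquad\sum_i2^{L_i+j_i}\le2\sum_i2^{L_i}.
\]
This takes $O(1+\sum_i(1+j_i))$ operations, and $t$ is a multiple of $9^{-1-\max_ij_i}$.
\end{lem}

\begin{proof}
Start with $I=[0,1)$, all $j_i=0$, and all points active. The weight of point $i$ is $2^{L_i+j_i}$. While some point is active, perform the following round. Split $I$ into three equal half-open intervals, and let $I'$ be one that contains the least active weight. Deactivate the points outside $I'$, and add one to $j_i$ for each point that stays active. Replace $I$ by the middle third of $I'$. At the end, return the left endpoint of $I$.

Let $W$ be the initial total weight. Each round multiplies the active weight by at most $2/3$, and every weight is at least one, so the process ends. Round $m$ adds at most $\frac13(\frac23)^{m-1}W$ to the total weight, and these amounts sum to at most $W$. Point $i$ is deactivated in round $j_i+1$, at the start of which $|I|=9^{-j_i}$. It lies outside $I'$ while $t$ lies in the middle third of $I'$, so $|t-t_i|\ge|I|/9$. Each round takes time linear in the number of active points.
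\end{proof}

\begin{lem}[A separating direction]\label{lem:direction}
Suppose that $\|e_u-e_v\|_{M^{-1}}>N^{-2}$ for all distinct representatives $u,v$. Given $G=M^{-1}$, one can compute in $O(n^2\log n)$ operations a vector $d$ such that $\|d\|_M\le\sqrt n$ and $|d_u-d_v|\ge N^{-18}$ for all distinct representatives $u,v$.
\end{lem}

\begin{proof}
\emph{One column separates each pair.} For each pair we have $(G_{uu}-G_{vu})+(G_{vv}-G_{uv})>N^{-4}$. So some column $j\in\{u,v\}$ has $|G_{uj}-G_{vj}|\ge N^{-4}/2$. Assign the pair to this column and give it level zero.

\emph{Combining the columns.} Place the columns of $G$ at the leaves of a binary tree of depth $\lceil\log_2n\rceil$. Process the internal nodes from the bottom up. A node whose children hold $d'$ and $d''$ receives the vector $d'+td''$, where $t$ is chosen as follows. For each pair $\{u,v\}$ assigned to a leaf below the node, let $\alpha'=d'_u-d'_v$ and $\alpha''=d''_u-d''_v$. Apply Lemma~\ref{lem:avoid} to the points $-\alpha'/\alpha''$ with the current levels of the pairs, omitting pairs with $\alpha''=0$. Then raise the level of each pair by its integer $j$, which we take to be zero for omitted pairs.

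If $|\alpha'|>2|\alpha''|$, then $|\alpha'+t\alpha''|\ge|\alpha'|/2$. Otherwise $|\alpha'+t\alpha''|\ge9^{-j-1}|\alpha''|$. In both cases
\[
|\alpha'+t\alpha''|\ge\frac{9^{-j}}{18}\max\{|\alpha'|,|\alpha''|\}.
\]

\emph{The vector at the root.} Let $d$ be this vector. Each node at most doubles the total weight of the pairs below it. So the final levels $L$ satisfy $\sum2^L\le\binom n2\cdot2n\le n^3$. Following a pair from its leaf to the root gives
\[
|d_u-d_v|\ge\frac{N^{-4}}2\cdot18^{-\lceil\log_2n\rceil}\cdot9^{-3\log_2n}\ge\frac{N^{-4}}{36n^{14}}\ge N^{-18}.
\]
Also $d=Gg$ for some $g\in[0,1]^n$, so $\|d\|_M^2=g^\top Gg\le n$.

\emph{Running time.} Each pair is processed at $O(\log n)$ nodes, and its integers $j$ add up to its final level, which is at most $3\log_2n$. Forming the node vectors takes $O(n^2)$ operations in total.
\end{proof}

The direction remains usable after $M$ and $x$ change, as long as it stays short.

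\begin{lem}[The query point]\label{lem:point}
Suppose that $\|d\|_M\le N$ and $|d_u-d_v|\ge N^{-18}$ for all distinct representatives. One can compute in $O(n^2)$ operations a spread point $z$ with $\|z-x\|_M\le1/100$.
\end{lem}

\begin{proof}
Take $z=x+td/(100N)$ with $t\in[0,1]$. Each pair of representatives has exactly one real value of $t$ at which $z_u=z_v$. Choose $t$ by applying Lemma~\ref{lem:avoid} to these values with all levels zero. Then $\sum_i2^{j_i}\le n^2$, so the cost is $O(n^2)$ and $9^{j_i}\le n^7$. Hence
\[
|z_u-z_v|\ge\frac{N^{-18}}{100N}\cdot\frac1{9n^7}\ge N^{-26}\ge\delta.\qedhere
\]
\end{proof}

\section{The complete algorithm and its termination}\label{sec:alg}

Start with singleton blocks, an empty list of rows, and $d$ undefined. Repeat the following steps.
\begin{enumerate}
\item \emph{Refresh.} Do this step only if $d$ is undefined or $\|d\|_M>N$. While two representatives $u,v$ satisfy $\|e_u-e_v\|_{M^{-1}}\le N^{-2}$, merge their blocks and keep $u$ as the representative. Then compute $d$ by Lemma~\ref{lem:direction}.
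\item \emph{Query.} Compute a spread point $z$ by Lemma~\ref{lem:point}. Sort the blocks by $z$ and pass the chain to the profile oracle. If the profile is zero, stop and return the chain.
\item \emph{Cut.} Form $b$ by \eqref{eq:cut}, run $\textsc{Insert}(b)$, and clean up.
\end{enumerate}

\begin{prop}[Termination and invariant]\label{prop:correct}
For any profile oracle for a family $\F$, the algorithm stops after $O(n\log n)$ queries and $O(n)$ refreshes. It returns a chain whose profile is zero, and every member of $\F$ is a union of blocks of this chain.
\end{prop}

\begin{proof}
\emph{Termination.} Blocks change only in a refresh, so the hypotheses of Lemma~\ref{lem:point} hold in every execution of step~2. By Lemmas~\ref{lem:cut} and~\ref{lem:point}, the vector in step~3 is admissible. The operations thus form a run, and Lemma~\ref{lem:global} bounds their number by $4B$. Every query except the last is followed by an insertion.

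\emph{Refreshes.} Between consecutive refreshes, $\|d\|_M$ grows from at most $\sqrt n$ to more than $N$. By Lemma~\ref{lem:progress}, one operation at most doubles it. So at least $\frac12\log_2N$ operations take place in between, and there are $O(1+B/\log N)=O(n)$ refreshes.

\emph{The invariant.} Fix $X\in\F$. We claim that $X$ is always a union of blocks and that $b_i(X)\le n\eta$ for every row. This holds initially. Lemma~\ref{lem:cut} shows that new cuts preserve the claim, and cleaning up introduces no new vectors. Lemma~\ref{lem:thin} shows that merges preserve it.
\end{proof}

\begin{proof}[Proof of part 1 of Theorem~\ref{thm:main}]
Run the algorithm with the profile oracle \eqref{eq:sfm}. Each query evaluates $h$ on one chain. The last profile is zero, so Lemma~\ref{lem:chain} applied to $h-\mu$ shows that $h(X)\ge\mu$ for every union of blocks $X$. By Proposition~\ref{prop:correct}, this includes the minimizers of $h$. Hence a prefix of the last chain with value $\mu$ is a minimizer.
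\end{proof}

\section{Complete time bound with short integers}\label{sec:time}

\begin{lem}[Implementation]\label{lem:implement}
Given the rounded profiles $(\beta_j)$, the algorithm can be implemented with $O(n^3\log n)$ arithmetic operations on integers of $O(\log n)$ bits, so that Proposition~\ref{prop:correct} still holds.
\end{lem}

\begin{proof}
Let $\xi$ be the largest power of two that is at most $N^{-C}$, for a large constant $C$. In this proof, $\poly$ denotes a power of $N$ whose exponent does not depend on $C$.

\emph{Stored data.} We store the rows, symmetric matrices $G\approx M^{-1}$ and $G_c\approx M_c^{-1}$, and numbers $m_i\approx b_i^\top M_{c_i}^{-1}b_i$. All stored values are rounded to multiples of $\xi$. The quantities $M$, $M_c$, $x$, $y$ and $\Psi$ keep their exact definitions in terms of the stored rows. We show by induction on the operations that Lemmas~\ref{lem:progress} and~\ref{lem:global} continue to hold.

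\emph{Ranges.} Lemma~\ref{lem:global} gives $w_i\le4S\le\poly$, so $I\preceq M_c\preceq M\preceq\poly\cdot I$. Since $\|b\|_\infty\ge1/n$, every insertion has $1/\poly\le q\le n$, and hence $1/N\le s\le\poly$. We also claim that $w_i\ge N^{-4}$ always. Every transfer has $\|\zeta\|_2\le1$, so it changes $\rho_i$ by at most $w_i\sqrt n$, plus a rounding error $\xi/w_i$. There are at most $8B\le N^2$ transfers in total. Therefore a row whose weight has been reset to a value in $[N^{-4},N^{-3}]$ is never reset again. A reset divides a weight by at most $4$, and the claim follows.

\emph{Inverses.} An operation adds at most two terms $\alpha bb^\top$ to $M$, each in one color $c$. For each term we update $G$ and $G_c$ by \eqref{eq:rankone}. For every row $i$ of color $c$ we subtract
\[
\frac{\alpha\ip{b_i}{G_cb}^2}{1+\alpha b^\top G_cb}
\]
from $m_i$, using the old $G_c$. For a new row we compute $m_i=b_i^\top G_cb_i$ directly. Before rounding, these updates leave $G^{-1}-M$, $G_c^{-1}-M_c$ and $m_i-b_i^\top G_cb_i$ unchanged. Rounding moves $G$ and $G_c$ by at most $n\xi$ in operator norm, so it changes these three differences by at most $\poly\cdot\xi$. There are fewer than $N^2$ operations, so the differences stay below $\poly\cdot\xi$. Consequently $x$, $\zeta$, $q$, $b^\top M_c^{-1}b$, $\ell_i$ and $\|e_u-e_v\|_{M^{-1}}^2$ are all computed with additive error $\poly\cdot\xi$.

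\emph{Decisions.} The interval prescribed for $s^2q$ has ratio $8$, while consecutive squares of powers of two have ratio $4$. So a valid $s$ can be found from the approximate $q$. The errors in the choice of color, in the center, in the test $\ip bx>\delta$ and in the new multipliers change the estimates of Lemma~\ref{lem:progress} by at most $\poly\cdot\xi$. The bounds on $\Psi$ and on the ratios were proved with more than $0.005$ to spare. For retirement, the proofs used only that retired rows have $\ell_i\le0.001$ and that rows of a clean state have $\ell_i\ge\kappa/2$. Both hold when $C$ is large, which completes the induction.

The merge test has a factor of two to spare in Lemma~\ref{lem:thin}. We run the merge test and Lemma~\ref{lem:direction} on the stored matrix $G$, and we round each node vector. This changes the bounds on $|d_u-d_v|$ and $\|d\|_M$ by at most $\poly\cdot\xi$. The point of Lemma~\ref{lem:point} is still spread, because its proof gave $N^{-26}$ in place of $\delta$. The count of refreshes is unaffected. Each parameter $t$ from Lemma~\ref{lem:avoid} has $O(\log n)$ bits, because all $j_i$ are $O(\log n)$.

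\emph{Cost.} There are $O(n)$ rows and $O(1)$ colors. So each operation, together with the tests that select it, takes $O(n^2)$ steps. The same holds for computing $x$, $\|d\|_M^2$ and $z$, and for sorting the blocks and listing the prefixes. A refresh takes one pass over the pairs for the merges and $O(n^2\log n)$ steps for Lemma~\ref{lem:direction}. With $O(n\log n)$ operations and $O(n)$ refreshes, the total is $O(n^3\log n)$.
\end{proof}

\begin{proof}[Proof of parts 2 and 3 of Theorem~\ref{thm:main}]
For one chain, computing $\mu$, the $H_j$ and $\sigma$ takes $O(n)$ subtractions and comparisons. The $O(\log n)$ binary digits of $\beta_j$ are found by long division of $H_j$ by $\sigma$, with one doubling, one comparison and at most one subtraction per digit. Over all chains this gives $O(n^2\log^2n)$ operations on function values. Lemma~\ref{lem:implement} accounts for the remaining work.
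\end{proof}

\begin{rem}
A product or quotient of $O(\log n)$-bit integers can be computed with $O(\log n)$ additions, subtractions and comparisons. So the algorithm is fully combinatorial in the sense of Iwata \cite{Iwa02}, with running time $O(n^2\log n\,\EO+n^3\log^2n)$ in that model. The bound of Iwata and Orlin \cite{IO09} there is $O((n^7\EO+n^8)\log n)$. The recent preprint \cite{PU26} also concerns this model; we have not compared our bound with it.
\end{rem}

\section{Parametric minimization and line search}

Proposition~\ref{prop:correct} holds for every profile oracle. Suppose that for each queried chain we can choose a submodular function $f$ that is nonnegative on the prefixes and nonpositive on $\F$. By Lemma~\ref{lem:chain}, the values $H_j=f(P_j)$ form a profile. When the algorithm stops, the same lemma shows that the last function $f$ is nonnegative on $\F$. In both applications below, the profile takes $O(n)$ arithmetic operations to compute from the values of $h$ on the chain.

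\begin{proof}[Proof of Theorem~\ref{thm:param}]
\emph{All values of the parameter.} Let $\phi^*$ be the lower convex envelope of the points $(a(X),h(X))$ for $X\subseteq U$. Let $\F$ consist of the sets whose points lie on $\phi^*$. For a queried chain, let $\phi\ge\phi^*$ be the lower convex envelope of the points of its prefixes, and put $f(X)=h(X)-\phi(a(X))$. This function is submodular, because $a>0$ and $-\phi$ is concave. It is nonnegative on the prefixes and nonpositive on $\F$.

At termination $f\ge0$ on $\F$, so $\phi\le\phi^*$ at every vertex of $\phi^*$. By convexity, $\phi=\phi^*$. Hence for every $\lambda$, some prefix of the last chain minimizes $h-\lambda a$.

\emph{The minimum-norm base.} The last profile is zero, so the points of all prefixes lie on $\phi^*$. The slopes $\lambda_j=(h(P_j)-h(P_{j-1}))/a(C_j)$ are therefore nondecreasing, and $P_{j-1}$ minimizes $h-\lambda_ja$. Set $x_u=\lambda_ja_u$ for $u\in C_j$. For every set $X$, submodularity gives
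\[
h(X)\ge\sum_j\bigl(h(P_{j-1}\cup(X\cap C_j))-h(P_{j-1})\bigr)\ge\sum_j\lambda_ja(X\cap C_j)=x(X).
\]
Also $x(P_j)=h(P_j)$ for all $j$, so $x$ lies in the base polytope. Any other point $x'$ of the base polytope satisfies
\[
\sum_u\frac{x_u}{a_u}(x'_u-x_u)=\sum_{j=1}^{p-1}(\lambda_j-\lambda_{j+1})\bigl(x'(P_j)-h(P_j)\bigr)\ge0.
\]
This is the optimality condition for minimizing $\sum_ux_u^2/a_u$, as in \cite{Fuj80}.

\emph{Line search.} The answer is $\lambda^*=\min\{h(X)/a(X):a(X)>0\}$. Let $\F$ be the family of sets that attain it, and fix an element $u_0$ with $a_{u_0}>0$. For a queried chain, let $\lambda$ be the least ratio $h(X)/a(X)$ over $X=\{u_0\}$ and the prefixes $X$ with $a(X)>0$. Then $\lambda\ge\lambda^*\ge0$. The function $f=h-\lambda a$ is submodular and nonpositive on $\F$. It is nonnegative on the prefixes, by the choice of $\lambda$ when $a(P_j)>0$ and by $h\ge0$ otherwise. At termination $f\ge0$ on $\F$, which gives $\lambda=\lambda^*$.
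\end{proof}

\end{document}
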